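\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\matR}{\mathbb{R}}
\newcommand{\matZ}{\mathbb{Z}}
\newcommand{\matH}{\mathbb{H}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\Out}{{\rm Out}}
\newcommand{\CAT}{{\rm CAT}}
\newcommand{\Fix}{{\rm Fix}}
\newcommand{\GL}{{\rm GL}}

\title[Closed negatively curved 5-manifolds that fiber]{Closed negatively curved 5-manifolds that fiber over the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The hyperbolic manifolds of dimension greater than three that are known to fiber over the circle, among them Martelli's 5-manifold with pseudo-Anosov monodromy, all have cusps. We dispense with the cusps at the price of an arbitrarily small variation of the curvature: for every $\varepsilon>0$ there is a \emph{closed} Riemannian 5-manifold with sectional curvature in $[-1-\varepsilon,-1]$ that fibers over the circle.

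The fiber is a closed aspherical smooth 4-manifold whose fundamental group is not hyperbolic and does not contain $\matZ\times\matZ$.
\end{abstract}

\maketitle

\section*{Introduction}
Italiano, Martelli and Migliorini \cite{IMM} discovered that a finite-volume hyperbolic 5-manifold can fiber over the circle. Martelli \cite[Theorem 6]{Mar} then gave a very symmetric example, whose monodromy is a pseudo-Anosov homeomorphism of a 4-manifold with boundary. In both papers the cusps are closed by coning off the boundary of the fibers, so the resulting compact spaces are not manifolds. Here we obtain closed manifolds.

\begin{teo} \label{main:teo}
For every $\varepsilon>0$ there is a closed orientable Riemannian 5-manifold $M$, with all sectional curvatures in $[-1-\varepsilon,-1]$, that fibers smoothly over the circle.
\end{teo}

As far as we know, no closed aspherical manifold of dimension greater than three with Gromov hyperbolic fundamental group was previously known to fiber over the circle. The fiber of $M$ has the group-theoretic properties that are found in \cite[Theorems 2 and 8]{Mar} for a singular space and for a manifold with boundary.

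\begin{teo} \label{fiber:teo}
There is a closed orientable aspherical smooth 4-manifold $F$ such that $\pi_1(F)$ is not Gromov hyperbolic, but is a subgroup of a Gromov hyperbolic group, and hence does not contain $\matZ\times\matZ$. The group $\Out(\pi_1(F))$ is infinite.
\end{teo}

No step of the proofs requires a computer.

\subsection*{Fibering in higher dimension}
It is conjectured that every odd-dimensional hyperbolic manifold of finite volume has a finite cover that fibers, see Kielak's survey \cite{Kie}. Beyond dimension three, the examples we are aware of are those of \cite{IMM, Mar} and the 7-manifolds recently built by Guo \cite{Guo}. All of them are cusped.

There are two standard ways to close a cusp with section $T^4$ compatibly with a fibration. We may collapse the 3-tori that bound the fibers. By Fujiwara -- Manning \cite{FM} this preserves negative curvature if the cusp is large, but it creates singularities. Alternatively, we may collapse a family of parallel circles contained in the fibers. By Schroeder \cite{Sch} this Dehn filling gives a non-positively curved manifold if the circles are long, but it creates a flat 3-torus.

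\subsection*{The construction of $M$}
We take the second way, and then destroy the flat 3-tori with a double branched covering. Branched coverings were used to eliminate flats by Brady \cite{Bra}, and to produce pinched metrics by Gromov and Thurston \cite{GT}.

We build a cusped hyperbolic 5-manifold $N$, a fibration $N\to S^1$, and an embedded totally geodesic 3-manifold $\Sigma\subset N$ transverse to the fibers. Every cusp has a direction $m$ that is tangent both to the fibers and to all the sheets of $\Sigma$. After filling along $m$, the submanifold $\Sigma$ closes up and meets each core 3-torus in closed geodesics with three independent directions. The manifold $M$ is a double covering of the filled manifold branched along the closure of $\Sigma$. The cores lift to hyperbolic 3-manifolds in $M$.

\subsection*{Sketch of the proof of Theorem \ref{main:teo}}
The fibration comes from a system of states and moves, in the sense of Jankiewicz -- Norin -- Wise \cite{JNW}, on the right-angled polytope $P$ used in \cite{IMM}. The underlying Morse theory is that of Bestvina -- Brady \cite{BB}, though we work directly with smooth functions. We found the states by transcribing to $P$ the face pairing of Martelli's cross-polytope \cite[Table 1]{Mar}. Their five-fold symmetry, which is essential here, comes from that paper, but our proofs do not rely on its results. The moves are given by the Gram matrix modulo two and the facets carry weights, as in \cite{Guo}.

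Each state singles out five involutions of $P$. Their fixed sets glue to form totally geodesic copies of $\matH^3$, which we call \emph{axes}. They contain the direction $m$ at all their cusps, and any invariant collection of disjoint axes is transverse to a fibration.

The axes cross each other, so we must discard most of them while keeping three directions in \emph{every} cusp. We do this with congruence conditions on some height functions that are constant along the axes. Each kind of crossing is excluded by its own prime, and the Chinese Remainder Theorem guarantees that no cusp is left empty. The remaining axes are very far apart, and this leaves enough room to pinch the curvature.

\subsection*{Comments and open questions}
Theorem \ref{main:teo} falls short of the most desirable statement in three respects.

\subsubsection*{Constant curvature}
We do not obtain a closed hyperbolic 5-manifold that fibers. We see no reason to expect that $M$ has a hyperbolic metric.

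\subsubsection*{The monodromy}
Our theorem strengthens the fibering part of \cite[Theorem 6]{Mar} from cusped to closed manifolds, but it provides no preferred representative of the monodromy. We do not know whether this is pseudo-Anosov in Martelli's sense, nor whether $F$ has a locally $\CAT(0)$ metric.

\subsubsection*{Other dimensions}
In dimension $n$ our strategy would require a negatively curved branched covering of the $(n-2)$-torus. We do not have one for $n\geq 7$.

\subsection*{Structure of the paper}
The states are defined in Section \ref{states:section} and the axes in Section \ref{axes:section}. The fibration is built in Section \ref{fibration:section}, and the axes are selected in Section \ref{sparse:section}. In Section \ref{closed:section} we construct $M$ and its metric, and prove both theorems.

\section{The polytope and its states} \label{states:section}

\subsection{The polytope $P$}
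We represent $\matH^5$ as the upper sheet of the hyperboloid $X_\infty^2=1+X_0^2+\cdots+X_4^2$, and read the indices $0,\ldots,4$ modulo 5. Let $\calV\cong(\matZ/2)^4$ be the group of subsets of $\matZ/5$ of even cardinality, under symmetric difference. We write $13$ for $\{1,3\}$, and so on. The non-zero elements of $\calV$ are
$$A_i=\{i-1,i+1\},\qquad B_i=\{i-2,i+2\},\qquad Q_i=A_i+B_i.$$
For $v\in\calV$ set
$$u_v=\frac12\Big(X_\infty+\sum_{k\in v}X_k-\sum_{k\notin v}X_k\Big).$$
The gradients of these functions on $\matH^5$ satisfy
\begin{equation} \label{gram:eqn}
\langle\nabla u_v,\nabla u_{v'}\rangle=1-\tfrac12|v+v'|+u_vu_{v'}.
\end{equation}

The inequalities $u_v\geq0$ define a right-angled polytope $P$ of finite volume, see \cite[Section 1.1]{IMM}. We identify its 16 facets with $\calV$. Two facets are \emph{adjacent} if $|v+v'|=2$. If $|v+v'|=4$ they are disjoint, and we call them \emph{opposite}. The \emph{center} of $P$ is the point with $X_\infty=1$.

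In the Klein model the ideal vertices are the points $\pm e_i$, and we give them the \emph{label} $i$. The facets at $e_i$ are those with $i\notin v$, and the other eight are at $-e_i$. Near $\pm e_i$ we use the half-space coordinates
\begin{equation} \label{half:eqn}
z=\frac1{X_\infty\mp X_i},\quad \xi_k=zX_k\ \ (k\neq i),\quad\text{so that}\quad X_\infty\pm X_i=\frac{z^2+|\xi|^2}z.
\end{equation}
For large $z$, the polytope is the vertical prism over a unit 4-cube. Its pairs of parallel facets have the form $v,v+Q_i$.

The translations of $\calV$ and the affine maps of $\matZ/5$ act on $P$ by signed permutations of the coordinates. They generate a group $K$ of isometries of $P$.

Let $W$ be the Coxeter group generated by the reflections $r_v$ in the facets. Its matrices have entries in $\matZ[\frac12]$. The polytopes $gP$ with $g\in W$ are the \emph{chambers}, and their ideal vertices are the \emph{cusps}. We use $g$ to transport to $gP$ the names of the facets, the labels, and the functions $u_v$ and $z$.

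\subsection{States and moves}
Regard $v\in \calV$ as a vector $(v_k)\in(\matZ/2)^5$ and consider the quadratic forms
$$q_1(v)=\sum_k v_kv_{k+1},\qquad q_2(v)=\sum_k v_kv_{k+2}.$$
The non-trivial zeroes of $q_1$, $q_2$, $q_1+q_2$ are respectively the $A_i$, the $B_i$, and the $Q_i$. Each form has six zeroes, and is therefore non-degenerate.

\begin{defn}
A \emph{state} is a function $s\colon\calV\to\{\pm1\}$ of the form $(-1)^{q_j+a}$, where $j\in\{1,2\}$ and $a\colon\calV\to\matZ/2$ is affine. The \emph{status} of the facet $v$ is $s(v)$.
\end{defn}

The \emph{standard state} $s_0=(-1)^{q_1}$ is positive precisely on $\emptyset,A_0,\ldots,A_4$. By non-degeneracy every state can be written as $s(v)=\pm(-1)^{q_j(v+t)}$. Doubling the indices exchanges $q_1$ and $q_2$, while shifting them preserves $s_0$. Hence \emph{up to the action of $K$ and a global sign, every pair consisting of a state and a label equals $(s_0,0)$}. We call this the \emph{standard case}.

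The \emph{move} at $v$ is the function
$$\mu_v(x)=-(-1)^{(q_1+q_2)(x+v)}.$$
It equals $-1$ exactly at $v$ and at the five facets opposite to $v$. The product of a state and a move is again a state.

\subsection{Heights}
Let $\delta_v$ be the standard basis of $\matZ^\calV$. Since $\mu_v$ is $-1$ at $v$ and $+1$ at the adjacent facets, the rule $r_v\mapsto(s_0(v)\delta_v,\mu_v)$ defines a homomorphism
$$(H,\mu)\colon W\longrightarrow\matZ^\calV\rtimes\{\pm1\}^\calV.$$
We give the chamber $gP$ the state $s_g=\mu(g)s_0$. A \emph{weight} is a function $w$ from $\calV$ to a real vector space, which is $\matR$ unless stated otherwise. Its \emph{height} is $h_w(g)=\sum_vH(g)_vw(v)$. When we cross a facet we have
$$s_{gr_v}=\mu_vs_g,\qquad h_w(gr_v)=h_w(g)+s_g(v)w(v).$$

The reduction of $H$ modulo 2 is the abelianization of $W$. So for even $n$ the set
$$W(n)=\{\gamma\in W\ |\ H(\gamma)\equiv0\bmod n\}$$
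is the kernel of the reduction of $(H,\mu)$ modulo $n$. It is a normal subgroup of finite index that contains all $n$-th powers. The commutator subgroup $W(2)$ is torsion-free and preserves the orientation and the states. For $\gamma\in W(2)$ we have $h_w(\gamma g)=h_w(\gamma)+h_w(g)$.

\section{The axes} \label{axes:section}

\subsection{Blocks and involutions}
A \emph{block} with label $i$ is a coset of the subgroup $\{\emptyset,A_i,B_i,Q_i\}$. There are 20 blocks, and two with distinct labels share exactly one element. The eight facets at an ideal vertex with label $i$ form two blocks with label $i$. We call them \emph{partners}, and denote the partner of $b$ by $b'$.

Let $\sigma_i\in K$ be induced by $k\mapsto2i-k$. The rows of the following table are the blocks with label 0. The signs are those of $s_0$, and $\sigma_0$ acts on each row by adding the element in the last column.
\begin{equation} \label{table:eqn}
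\begin{array}{c|llll|c}
 & v & v+A_0 & v+B_0 & v+Q_0 & \sigma_0\\ \hline
b_0 & \emptyset\ (+) & 14\ (+) & 23\ (-) & 1234\ (-) & \emptyset\\
b_1 & 13\ (+) & 34\ (-) & 12\ (-) & 24\ (+) & Q_0\\
b_2 & 01\ (-) & 04\ (-) & 0123\ (-) & 0234\ (-) & A_0\\
b_3 & 02\ (+) & 0124\ (-) & 03\ (+) & 0134\ (-) & B_0
\end{array}
\end{equation}
Here $b_0'=b_1$ and $b_2'=b_3$.

A block $b$ with label $i$ determines the involution $\iota_b(v)=\sigma_i(v+x)+x$, where $x$ is any element of $b$. It fixes $b$ pointwise, adds $Q_i$ on $b'$, and adds $A_i$ and $B_i$ respectively on the other two blocks with label $i$. We say that $b$ is \emph{adapted} to the state $s$ if $s(\iota_bv)=-s(v)$ whenever $v$ and $\iota_bv$ are adjacent.

\begin{lemma} \label{adapted:lemma}
Every state has exactly one adapted block with each label. In the standard case it is $b_3$, and $\Fix(\iota_{b_3})=\{X_1=X_4,\ X_2=-X_3\}$.
\end{lemma}
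\begin{proof}
It suffices to treat the standard case. The involutions of $b_0,b_1,b_2$ exchange respectively the adjacent pairs $\{01,04\}$, $\{01,0123\}$, $\{\emptyset,14\}$, and the status is constant on each pair. The adjacent pairs exchanged by $\iota_{b_3}=\sigma_0+B_0$ are
\begin{equation} \label{pairs:eqn}
\{\emptyset,23\},\qquad\{14,1234\},\qquad\{13,34\},\qquad\{24,12\},
\end{equation}
and each contains both statuses. This involution fixes $X_0$ and sends $(X_1,X_2,X_3,X_4)$ to $(X_4,-X_3,-X_2,X_1)$.
\end{proof}

\subsection{Definition of the axes}
The 3-dimensional polyhedron $D_b=P\cap\Fix(\iota_b)$ contains the center of $P$. It has two ideal vertices, both with the label of $b$. We have $u_v=u_{\iota_bv}$ on $D_b$, so $D_b$ misses the facets in $b'$. Its \emph{faces} are cut out by the four facets $v\in b$ and by the four adjacent pairs $\{v,\iota_bv\}$. Faces that meet are orthogonal by \eqref{gram:eqn}.

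The corresponding elements $r_v$ and $r_vr_{\iota_bv}$ commute with $\iota_b$, and act on $\Fix(\iota_b)$ as the reflections in these faces. If $W_b<W$ is the group they generate, then $\Fix(\iota_b)$ is tessellated by the polyhedra $gD_b$ with $g\in W_b$. The functions $\mu_v$ for $v\in b$ and $\mu_v\mu_{\iota_bv}$ are $\iota_b$-invariant. Therefore, if $b$ is adapted to $s_g$, it is adapted to $s_{gg'}$ for all $g'\in W_b$.

\begin{defn}
An \emph{axis} of \emph{type} $b$ is a subspace $g\,\Fix(\iota_b)\cong\matH^3$ such that $b$ is adapted to $s_g$. Its label is that of $b$. The \emph{chambers of the axis} are those whose center lies on it, that is the $gg'P$ with $g'\in W_b$.
\end{defn}

By Lemma \ref{adapted:lemma}, the center of each chamber lies on exactly one axis with each label.

\subsection{The cusps}
Consider the following three families of parallel lines in $\matR^3$:
$$\{y_2,y_3\text{ even}\},\qquad\{y_1\text{ even},\ y_3\text{ odd}\},\qquad\{y_1,y_2\text{ odd}\}.$$
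We call these pairwise disjoint lines \emph{rods}, and denote their union by $\calR$. We parametrize each \emph{family} by $\matZ^2$, so that a unit step changes one coordinate by 2.

\begin{lemma} \label{cusp:lemma}
Every cusp has Euclidean coordinates $x_1,\ldots,x_4$, in which the chambers lie over the unit cubes centered at $\matZ^4$, with the following properties.
\begin{enumerate}
\item In each cube, the facets in the directions $\pm x_1,\pm x_2$ have status $\pm 1$ and form a fixed block $b$. The two facets in the directions $\pm x_3$ have equal status, and so do those in the directions $\pm x_4$.
\item The axes ending at the cusp are the vertical subspaces over the preimages of the rods under the map
$$y=(x_1+x_2,\ x_3+x_4,\ x_3-x_4).$$
The first family has type $b$. The types of the other two families are the two blocks with the same label that are distinct from $b$ and $b'$.
\end{enumerate}
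\end{lemma}

We call $b$ the \emph{leading block} of the cusp, and set
$$m=\partial_{x_1}-\partial_{x_2},\qquad V=\partial_{x_1}+\partial_{x_2}.$$
Thus every axis ending at the cusp is tangent to $m$.

\begin{proof}
Let $i$ be the label of the cusp. By \eqref{table:eqn}, in any one cube the parallel facets have opposite statuses in one block $b$, and equal statuses in $b'$. Crossing a facet changes the status of that facet and of the parallel one, and not those of the other six. This proves (1). We place the origin so that the state of the cube $n\in\matZ^4$ is constant on $b'$ exactly when $n_3+n_4$ is even.

Each cube contributes the axis with label $i$ through its center, and there are no other axes. If $n_3+n_4$ is even, the picture is that of the standard case at $-e_0$. The axis has type $b$ and is parallel to $\partial_{x_1},\partial_{x_2}$. This gives the first family.

If $n_3+n_4$ is odd, the picture is that of the standard case at $e_0$. Let $a_j(n)=a_j(0)+n_jQ_i$ be the facet in the direction $+x_j$. The adapted involution exchanges $a_1(n)$ with $a_2(n)+Q_i$. So it fixes the direction $m$, and the type of the axis alternates with the parity of $n_1+n_2$. On $b'$ it adds $a_1(n)+a_2(n)$. Hence it fixes $\partial_{x_3}+\partial_{x_4}$ if $\sum_ja_j(n)=\emptyset$, and $\partial_{x_3}-\partial_{x_4}$ otherwise. This also alternates with the parity of $n_1+n_2$. After reversing $x_4$ if necessary, we get the other two families.
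\end{proof}

Write $a_j=a_j(0)$. By (1), for every weight $w$ and every starting cube, two steps in the direction $+x_j$ change $h_w$ by
\begin{equation} \label{steps:eqn}
w(a_j)+w(a_j+Q_i)\quad(j=1,2),\qquad\pm\big(w(a_j)-w(a_j+Q_i)\big)\quad(j=3,4).
\end{equation}
The sign depends neither on $w$ nor on the cube. In particular the stabilizer of the cusp in $W(n)$ is the translation group $2n\matZ^4$.

\section{The fibration} \label{fibration:section}
In this section we prove the following.

\begin{prop} \label{fibration:prop}
Let $\Gamma<W(2)$ have finite index, and let $\calA$ be a $\Gamma$-invariant set of pairwise disjoint axes, with image $\Sigma$ in $N=\matH^5/\Gamma$. There is a submersion $f\colon N\to\matR/\matZ$ whose restriction to $\Sigma$ is a submersion, and which far enough in each cusp is an affine function of $y$.
\end{prop}

\subsection{Signs on the faces of the axes}
We use the positive integral weight
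$$w(v)=1+\sum_{k\in v}(k+1),\qquad k\in\{0,\ldots,4\}.$$
The sum $w(v)+w(v+Q_i)$ is constant on each block with label $i$. So by \eqref{steps:eqn} the height $h_w$ has, at each cusp, the same periods as some affine function $L$ of $y$.

Let $b$ be adapted to $s$ and set $D=D_b$. The \emph{flux} of a facet $v$ of $P$ is $s(v)w(v)$. The flux of a face of $D$ is the sum of the fluxes of the one or two facets that define it.

After a reduction to the standard case the weight becomes $w(v)=w(\emptyset)+\sum_{k\in v}\omega_k$, where the numbers $|\omega_k|$ are distinct. The faces \eqref{pairs:eqn} then have fluxes
\begin{equation} \label{flux:eqn}
-\omega_2-\omega_3,\qquad-\omega_2-\omega_3,\qquad\omega_1-\omega_4,\qquad\omega_4-\omega_1.
\end{equation}
So no flux vanishes. The \emph{sign} of a facet or face is that of its flux.

We define a constant horizontal vector field $V'$ on each axis near each of its cusps. For the first family of Lemma \ref{cusp:lemma} we set $V'=V$. For the other two, a horospherical section of the axis is tiled by squares, whose sides in the standard case are \eqref{pairs:eqn}. The last two sides are parallel to $m$ and have opposite signs. We let $V'$ be the unit vector orthogonal to them that points towards the positive one.

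Neighbouring squares define the same $V'$. Indeed, a common side has opposite signs in the two squares, and crossing a side does not affect the signs of the two sides orthogonal to it.

\subsection{A function on each chamber}
Let $E$ be either $P$ or $D$, and let $u_\phi$ be the function $u_v$ that defines its codimension one face $\phi$. We say that a function $\varphi$ is \emph{rising} on $E$ at $x$ if there is a vector $Y$ at $x$, tangent to the subspace spanned by $E$, such that
$$Y\varphi>0,\qquad{\rm sign}(\phi)\,Yu_\phi\leq0\quad\text{for every }\phi\ni x.$$
The differentials $du_\phi$ involved are independent, so we may perturb $Y$ to make all the inequalities strict. On a compact subset of $E$ this has two consequences. First, being rising is a $C^1$-open condition. Second, for small $\eta>0$ we may require the inequalities for all $\phi$ with $u_\phi(x)\leq\eta$.

Given a large $Z$, let $\bar P$ and $\bar D$ be obtained by removing $\{z>2Z\}$ at every ideal vertex. We call $\{Z\leq z\leq2Z\}$ the \emph{collars}.

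\begin{lemma} \label{rising:lemma}
If $Z$ is large enough, then for every state and every adapted block there is a smooth function $\varphi$ that is rising on $\bar P$, whose restriction is rising on $\bar D$, and that satisfies $V\varphi\geq0$ in the collars of $\bar P$ and $V'\varphi\geq0$ in those of $\bar D$.
\end{lemma}
\begin{proof}
Reversing the state amounts to changing the signs of $\varphi,V,V'$, so we work in the standard case. We construct a function $G$ that works for $P$ and vanishes on $D$, and then one that works for $D$.

\emph{The polytope $P$.} Start with $G=X_2+X_3$. We have $|\nabla G|^2=2+G^2$, and on the facet $v$ we have
$$\langle\nabla G,\nabla u_v\rangle=|v\cap\{2,3\}|-1.$$
The four facets containing $\{2,3\}$ are negative. Among the four disjoint from $\{2,3\}$, the facets $\emptyset$ and $14$ are positive. So $\nabla G$ satisfies the required inequality on every facet except $01$ and $04$.

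At $x\in P$, let $Y$ be $\nabla G$ plus the gradients of those functions among $u_{01},u_{04}$ that vanish at $x$. All the inequalities on the facets now hold. Moreover $YG=2+G^2-j$, where $j\leq2$ is the number of added terms. If $j=2$ then $G(x)>0$, because
$$G+u_{01}+u_{04}=X_\infty+X_0>0.$$
Hence $G$ is rising everywhere.

We turn to the cusps. The vector $V$ is the sum of the outward normals to the two positive facets of the leading block. By \eqref{table:eqn} and cyclic symmetry,
$$V=\partial_{\xi_{i+2}}+\partial_{\xi_{i-2}}\ \text{ at }e_i,\qquad V=\partial_{\xi_{i+1}}+\partial_{\xi_{i-1}}\ \text{ at }-e_i.$$
For $i=0,1,4$ we have $G=(\xi_2+\xi_3)/z$. So $VG>0$ at $e_0,\pm e_1,\pm e_4$, and $VG=0$ at $-e_0$.

At $\pm e_2$ and $\pm e_3$, formula \eqref{half:eqn} gives $\partial_zG=\pm\frac12+O(z^{-2})$ and $VG=O(z^{-1})$. Far in these four cusps, and away from $D$, we add to $G$ the term $\chi(z)(x_1+x_2)$. Here $x$ is centered at the cube, and $\chi$ increases from 0 to 1 with $\chi'\leq\frac14$. The function is still rising there, with $Y=\pm\partial_z$, and now $VG>0$ for large $z$. We take $Z$ beyond this point.

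\emph{The polyhedron $D$.} The faces of $D$ opposite to each $a\in b_3$ are:
$$\begin{array}{l|lll}
02\ (+) & 0134\ (-) & \{14,1234\} & \{13,34\}\\
03\ (+) & 0124\ (-) & \{14,1234\} & \{24,12\}\\
0124\ (-) & 03\ (+) & \{\emptyset,23\} & \{13,34\}\\
0134\ (-) & 02\ (+) & \{\emptyset,23\} & \{24,12\}
\end{array}$$
By \eqref{flux:eqn} there is an $a\in b_3$ whose three opposite faces all have sign $-s_0(a)$. Set $G'=-s_0(a)u_a$. Its gradient is tangent to $D$, and \eqref{gram:eqn} shows that $G'$ is rising on $D$ with $Y=\nabla G'$.

At $-e_0$ the facet $a$ belongs to the leading block, so $VG'>0$. At $e_0$, formula \eqref{half:eqn} gives $2zu_a=z^2-1+|\xi-\xi^a|^2$, where $\xi^a$ is the vertex of the cube that lies on the four facets adjacent to $a$. By the choice of $a$, the vector $s_0(a)V'$ points towards a side of the square that is adjacent to $a$. Hence $V'G'\geq0$ on $D$.

The function $\varphi=G+\epsilon G'$ has all the required properties for small $\epsilon>0$.
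\end{proof}

\subsection{Proof of Proposition \ref{fibration:prop}}
Fix one function as in Lemma \ref{rising:lemma} for each state and label. The center of a chamber $gP$ lies on at most one axis of $\calA$. Let $\varphi_g$ be the function associated with $s_g$ and with the label of that axis, or with the label 0 if there is none.

Choose $\eta>0$ as in the definition of rising, for all these finitely many functions. We also take it so small that, at each point of $\bar P$, the facets with $u_v\leq\eta$ are pairwise adjacent, and in the collars are incident to the ideal vertex. Finally we require that the faces of $\bar P$ or $\bar D$ with $u_\phi\leq\eta$ at a point have independent differentials there.

Let $\beta\colon[0,\infty)\to\matR$ be smooth, with $\beta(t)=\frac12-t$ near 0, with $\beta'<0$ on $[0,\eta)$, and with $\beta=0$ on $[\eta,\infty)$. Let $\zeta$ be smooth, equal to 0 near 0 and to 1 on $[\eta/2,\infty)$. On $g\bar P$ define
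$$f_0=h_w(g)+\sum_vs_g(v)w(v)\beta(u_v),\qquad f_1=f_0+\delta\,\varphi_g\prod_v\zeta(u_v).$$
These formulas match smoothly across a facet $v$. Indeed, the height and the term of $v$ together give an affine function of the signed coordinate $u_v$, the terms of the adjacent facets are unchanged, and the others vanish nearby. We have $f_1(\gamma x)=f_1(x)+h_w(\gamma)$ for $\gamma\in\Gamma$.

Let $E$ be a truncated chamber, or a truncated polyhedron $gD_b$ of an axis in $\calA$. On $E$ we have
$$df_0=\sum_\phi{\rm flux}(\phi)\,\beta'(u_\phi)\,du_\phi.$$
On the compact set where some $u_\phi\leq\eta/2$ this form has no zeroes, so neither has $df_1|_E$ if $\delta>0$ is small. Elsewhere $f_1=f_0+\delta\varphi_g$, and the rising vector gives $Yf_0\geq0$ and $Y\varphi_g>0$. Hence $f_1$ and its restrictions to the axes of $\calA$ have no critical points.

In the collars we have $Vf_0\geq0$, with a positive lower bound where $u_v\leq\eta/2$ for some $v$ in the leading block. At the other points $V$ annihilates $\prod\zeta(u_v)$, and $V\varphi_g\geq0$. So $Vf_1\geq0$ for small $\delta$. The same argument, applied to the two sides transverse to $V'$, gives $V'f_1\geq0$ along the axes of $\calA$. These periodic functions do not vanish identically on any horosphere. Averaging, we get $VL>0$ and $V'L>0$.

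Choose the functions $L$ equivariantly. In the collars set $f=(1-\chi(z))f_1+\chi(z)L$, where $\chi$ increases from 0 to 1, and extend $f$ by $L$ to the rest of the cusps. Where $\chi=0$ we have $df=df_1$. Where $\chi>0$ we have $Vf>0$, and $V'f>0$ along the axes of $\calA$. Since $w$ is integral, $f$ descends to the required map. \qed

\section{A sparse system of axes} \label{sparse:section}
Remove from $\matH^5$ the horoballs $\{z>Z_0\}$ at all cusps. We fix $Z_0$ so large that they are disjoint and each meets only the chambers and the axes that end at its center. The group $W$ acts cocompactly on the remaining space $\matH_0$.

\begin{prop} \label{sparse:prop}
For every $r>0$ there are an integer $R>0$, an odd prime $p$, and constants $c_0,C_0>0$ with the following property. For every sufficiently large prime $q$ there is a set $\calA$ of axes such that:
\begin{enumerate}
\item $\calA$ is invariant under $\Gamma_1=\{\gamma\in W(2qR)\ |\ \gamma\equiv I\bmod p\}$;
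\item no ball of radius $r$ centered in $\matH_0$ meets two axes of $\calA$;
\item in each family of each cusp, the rods of $\calA$ are obtained from a coset of $qR\matZ^2$ by moving each rod a distance at most $C_0$;
\item in each cusp, two non-parallel rods of $\calA$ are at distance at least $c_0q$.
\end{enumerate}
\end{prop}

The axes of $\calA$ are pairwise disjoint, by (2) and because distinct rods are disjoint. To prove the proposition we need two kinds of invariants of axes.

\subsection{Axes with distinct labels}
A weight $w$ is \emph{null} for a block $b$ with label $i$ if it vanishes on $b$, has sum zero on $b'$, and is $\iota_b$-invariant on the other two blocks $c,c'$ with label $i$. Then $h_w$ takes the same value $w[\alpha]$ on all the chambers of an axis $\alpha$ of type $b$, since no face of $D_b$ has any flux.

Fix $v\in b'$, $x\in c$, $x'\in c'$ and consider the three pairs of numbers
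\begin{equation} \label{slopes:eqn}
\begin{gathered}
\big(w(v)+w(v+A_i),\ w(v)+w(v+B_i)\big),\\
\big(w(x)+w(x+Q_i),\ w(x')-w(x'+Q_i)\big),\\
\big(w(x)-w(x+Q_i),\ w(x')+w(x'+Q_i)\big).
\end{gathered}
\end{equation}

\begin{lemma} \label{affine:lemma}
On each family of type $b$ the function $w[\cdot]$ is affine. Its slopes are given by the first, second, or third pair in \eqref{slopes:eqn}, according as the leading block is $b$, $c$, or $c'$. This holds up to order and signs that do not depend on $w$.
\end{lemma}
\begin{proof}
If the leading block is $c$ or $c'$, the unit steps in the family are obtained by moving two cubes in the directions $x_1$ and $x_3$. The claim follows from \eqref{steps:eqn} and the $\iota_b$-invariance of $w$.

If the leading block is $b$, the unit steps are $n\mapsto n+(0,0,1,\pm1)$. Each crosses two adjacent facets of $b'$ with equal status. These differ by $A_i$ for one step and by $B_i$ for the other. After either step the status is reversed, and each of the two pairs of facets is replaced by its complement in $b'$, whose total weight is the opposite. So the increments are constant, and are as stated.
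\end{proof}

The six numbers in \eqref{slopes:eqn} can be given arbitrary integer values by a null weight with values in $\frac12\matZ$. A \emph{chart} for $b$ is a map
$$\Psi(\alpha)=\big(\lfloor w[\alpha]\rfloor,\lfloor w'[\alpha]\rfloor\big)\in\matZ^2,$$
where $w,w'$ are two such weights whose corresponding pairs form three bases of $\matZ^2$. By Lemma \ref{affine:lemma}, a chart restricts to an affine isomorphism on every family of type $b$.

\begin{lemma} \label{common:lemma}
Two blocks with distinct labels have charts whose first coordinates are defined by the same integral weight.
\end{lemma}
\begin{proof}
Up to the action of $K$, the blocks contain $\emptyset$ and have labels 0 and 1. Set
$$w(04)=w(01)=w(12)=1,\qquad w(24)=-1,$$
and $w=0$ elsewhere. By \eqref{table:eqn} this weight is null for $b_0$. With $v=13$, $x=01$, $x'=02$, its pairs are $(0,1),(1,0),(1,0)$, and each can be completed to a basis. The symmetry $k\mapsto1-k$ preserves $w$ and exchanges the two blocks.
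\end{proof}

\subsection{Axes with the same label}
Fix a label $i$. Assign to its four blocks four vectors $d_b\in\matZ^3$, any three of which form a basis; for instance the standard basis and its sum. Fix surjections $\pi_b\colon\matZ^3\to\matZ^2$ with kernel $\matZ d_b$. Choose $\theta_b\in\matR^3$ so that the four closed geodesics $\ell_b=\theta_b+\matR d_b$ in $\matR^3/\matZ^3$ are disjoint.

For each block $c$ with label $i$ pick $x_c\in c$, and let $c^A,c^B$ be the blocks whose involutions add $A_i,B_i$ on $c$. Define a weight with values in $\matZ^3$ by
$$\Theta(x_c+jA_i+kB_i)=d_c+(-1)^jd_{c^A}+(-1)^kd_{c^B},\qquad j,k\in\{0,1\}.$$
If $gP$ is a chamber of an axis $\alpha$ of type $b$ and label $i$, set
$$\Theta[\alpha]=\pi_b\Big(h_\Theta(g)+\frac14\sum_{v\in b}s_g(v)\Theta(v)\Big).$$

\begin{lemma} \label{Theta:lemma}
The vector $\Theta[\alpha]$ is integral and does not depend on the chamber. At each cusp with label $i$, the height $h_\Theta$ differs by a uniformly bounded amount from an affine function of $y$, whose linear part lies in a fixed finite subset of $\GL_3(\matZ)$. For each family there is a $U\in\GL_2(\matZ)$ such that a shift by $a\in4\matZ^2$ changes $\Theta[\cdot]$ by $2Ua$.
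\end{lemma}
\begin{proof}
By \eqref{table:eqn} we have $s_g(v+Q_i)=-s_g(v)$ on the adapted block $b$. So the sum equals $\pm4d_{b^A}$ or $\pm4d_{b^B}$, and $\Theta[\alpha]$ is integral.

If we cross $v\in b$, the height changes by $s_g(v)\Theta(v)$. The second term changes by $-\frac12s_g(v)(\Theta(v)-\Theta(v+Q_i))$, so the total change is $\pm d_b$. If we cross an adjacent pair $\{v,\iota_bv\}$, the height changes by $\pm2d_b$, and the statuses on $b$ do not change because $\mu_v$ and $\mu_{\iota_bv}$ agree there. Hence $\Theta[\alpha]$ is well defined.

Let $c$ be the leading block of a cusp. By \eqref{steps:eqn}, the linear function with the periods of $h_\Theta$ is $y_1d_c\pm y_2d\pm y_3d'$, where $\{d,d'\}=\{d_{c^A},d_{c^B}\}$. It sends the direction of the rods of type $b$ to $\pm d_b$, since $\pi_bh_\Theta$ is bounded along them. A shift by $a\in4\matZ^2$ is induced by a translation in $4\matZ^4<W(2)$, and changes the two transverse coordinates by $2a$. This proves the last assertion.
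\end{proof}

\subsection{Proof of Proposition \ref{sparse:prop}}
There is a finite set $S\subset W$ such that any two axes meeting a ball as in (2) have chambers of the form $gP$ and $g\sigma P$ with $\sigma\in S$. We call two such axes \emph{close}. The difference $H(g\sigma)-H(g)$ is bounded in terms of $r$.

\emph{First condition.} To each unordered pair of blocks with distinct labels assign its own odd prime, large in terms of $r$. We call these primes and the number 4 the \emph{moduli}, and let $R$ be their product.

For each block $b$ and modulus $\nu$ choose a chart $\Psi_{b,\nu}$ and a vector $t_{b,\nu}\in\matZ^2$. If $b$ belongs to the pair of $\nu$, we use the charts of Lemma \ref{common:lemma}, with the vector $(0,0)$ for one block of the pair and $(\frac{\nu-1}2,0)$ for the other. The remaining choices are arbitrary. The first condition on an axis $\alpha$ of type $b$ is
\begin{equation} \label{first:eqn}
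\Psi_{b,\nu}(\alpha)\equiv t_{b,\nu}\pmod\nu\qquad\text{for every modulus }\nu.
\end{equation}

\emph{Second condition.} Choose a prime $p$, large in terms of $r$, such that $\sigma\iota_b\sigma^{-1}\not\equiv\iota_b\bmod p$ whenever $\sigma\in S$ and $\sigma\iota_b\sigma^{-1}\neq\iota_b$. Fix an injection of the finite set $\GL_6(\matZ/p)$ into $\matZ^2$. Let $\kappa(\alpha)\in\matZ^2$ be the image of the reduction of the half-turn $g\iota_bg^{-1}$ about $\alpha$. Thus distinct close axes of the same type have distinct values of $\kappa$.

For a prime $q$ much larger than all the previous data, the second condition is
\begin{equation} \label{second:eqn}
\Theta[\alpha]\equiv\pi_b\lfloor q\theta_b\rfloor+2pR\,\kappa(\alpha)\pmod q.
\end{equation}
Let $\calA$ be the set of axes that satisfy \eqref{first:eqn} and \eqref{second:eqn}. Both conditions are preserved by $\Gamma_1$, so (1) holds.

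We prove (2). Suppose that $\alpha,\alpha'\in\calA$ are distinct and close. If their labels differ, let $w$ and $\nu$ be the weight and the prime of their pair of types. Then $w[\alpha]-w[\alpha']$ is bounded in terms of $r$ and congruent to $\pm\frac{\nu-1}2$ modulo $\nu$, which is impossible.

If they have the same type, then $\Theta[\alpha]-\Theta[\alpha']$ has norm less than $p$. It is congruent modulo $q$ to $2pR(\kappa(\alpha)-\kappa(\alpha'))$, whose norm lies between $2p$ and $q/2$. This is also impossible.

In the remaining case they have the same label and distinct types. By \eqref{second:eqn}, for every chamber $gP$ of an axis in $\calA$ of type $b$, the point $h_\Theta(g)/q$ lies within $O(1/q)$ of $\ell_b$ in $\matR^3/\matZ^3$. The geodesics $\ell_b$ are disjoint, so the values of $h_\Theta$ on chambers of $\alpha$ and of $\alpha'$ differ by at least a fixed multiple of $q$. This completes the proof of (2). Together with Lemma \ref{Theta:lemma}, it also proves (4).

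We prove (3). In a given family, \eqref{first:eqn} selects one coset of $R\matZ^2$ by the Chinese Remainder Theorem. Within it, by Lemma \ref{Theta:lemma}, condition \eqref{second:eqn} without its last term would select one coset $\mathcal C$ of $qR\matZ^2$. So a rod $a$ belongs to $\calA$ if and only if
$$a-pR\,U^{-1}\kappa(a)\in\mathcal C.$$
A parabolic translation $\gamma$ satisfies $(\gamma-I)^3=0$, whence $\gamma^p\equiv I\bmod p$. So $\kappa$ is invariant under shifts by $4p\matZ^2$, which contains $pR\matZ^2$. It follows that $a\mapsto a+pR\,U^{-1}\kappa(a)$ is a bijection from $\mathcal C$ to the selected rods. The displacement is bounded independently of $q$. \qed

\section{The closed manifold} \label{closed:section}
We fix $r$, to be chosen in Section \ref{cone:subsection}, and take $\calA$ as in Proposition \ref{sparse:prop}.

\subsection{A finite cover}
We need a manifold in which the image of $\calA$ bounds modulo 2. To pinch the curvature later, its cusps must have size comparable to $q$.

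We use a theorem of Chesebro -- DeBlois -- Wilton \cite[Theorem 1.3]{CDW}: if the fundamental group of a compact virtually special cube complex is hyperbolic relative to finitely generated abelian subgroups, then each of its relatively quasiconvex subgroups is a retract of a subgroup of finite index. The quotient of the Davis complex of $W$ by $W(2)$ is such a complex \cite{HW}. So the theorem applies to the geometrically finite subgroups of $W(2)$.

\begin{lemma} \label{cover:lemma}
There is an integer $C$, independent of $q$, and a finite-index subgroup $\Gamma_2<\Gamma_1$ containing all $Cq$-th powers in $W$, such that the union of $\calA$ bounds a $\Gamma_2$-invariant locally finite 4-chain modulo 2.
\end{lemma}
\begin{proof}
The hyperplane $\{X_1=X_4\}$ contains $\Fix(\iota_{b_3})$ and is preserved by $W_{b_3}$. Indeed it is orthogonal to the facets in $b_0\cup b_3$, and its normal vector is reversed by $r_{13}r_{34}$ and $r_{24}r_{12}$. Using $K$ we get such a hyperplane $Y_b$ for every block. Then $Y(\alpha)=gY_b$ is well defined for an axis $\alpha=g\,\Fix(\iota_b)$.

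Like $\Fix(\iota_b)$, the hyperplane $Y_b$ is the fixed set of an involution of $P$, and is tessellated by translates of $Y_b\cap P$ under its stabilizer. So its stabilizer $S_b$ in $W(2)$ is a lattice in $Y_b$, and there is a retraction $\rho_b$ onto $S_b$ from a finite-index subgroup of $W$. These data do not depend on $q$.

Let $J_b$ be generated by the squares in $S_b\cap\Gamma_1$; it has finite index in $S_b$. Let $\Gamma_2$ be the intersection of $\Gamma_1$ with all the $W$-conjugates of the groups $\rho_b^{-1}(J_b)$. The exponent $e$ of $W/\Gamma_1$ divides a fixed multiple of $q$. If the domain of $\rho_b$ has index $k$, then $\rho_b^{-1}(J_b)$ contains all $(2e\,k!)$-th powers. This gives $C$.

For each $b$ and each $Y\in WY_b$, the axes $\alpha\in\calA$ of type $b$ with $Y(\alpha)=Y$ are disjoint hyperplanes of $Y$. Colour the complementary regions alternately black and white. The stabilizer of $Y$ in $\Gamma_1$ preserves or exchanges the colours. The stabilizer in $\Gamma_2$ consists of products of squares of its elements, so it preserves them. We can therefore choose all the colourings $\Gamma_2$-equivariantly. The sum of the black regions is the required chain.
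\end{proof}

We may assume that $R$ divides $C$. Set
$$n=2Cq,\qquad\Gamma=\Gamma_2\cap W(n),\qquad N=\matH^5/\Gamma,$$
and let $\Sigma\subset N$ be the image of $\calA$. The stabilizer of every cusp in $\Gamma$ is $2n\matZ^4$, while that in $\Gamma_2$ contains $n\matZ^4$.

\subsection{The manifold $M$ and its fibration} \label{M:subsection}
The direction $m$ fibers each cusp section $\matR^4/2n\matZ^4$ in circles over a 3-torus. Truncate the cusps and attach the associated disc bundles. We get a closed orientable manifold $\hat N$. The sheets of $\Sigma$ are unions of these circles, so $\Sigma$ extends to a closed submanifold $\hat\Sigma$, by adding the discs over the rods. The map $f$ of Proposition \ref{fibration:prop} extends to $\hat N$ as a map that is constant on the discs. It is a submersion both on $\hat N$ and on $\hat\Sigma$.

Intersection with the chain of Lemma \ref{cover:lemma} defines a homomorphism $\pi_1(N\setminus\Sigma)\to\matZ/2$ that is non-trivial on all the meridians of $\Sigma$. It vanishes on the filled circles, because these run twice around closed curves in $\matH^5/\Gamma_2$. So it defines a double covering
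$$M\longrightarrow\hat N$$
branched along $\hat\Sigma$. We give $M$ the smooth structure in which the polar coordinates $(\rho,\theta)$ normal to $\hat\Sigma$ lift to polar coordinates $(\rho,\theta/2)$.

After composing the covering with a radial map that squares $\rho$ near $\hat\Sigma$, we get a smooth map $M\to\hat N$. It is a local diffeomorphism off the branch locus, and maps the branch locus diffeomorphically onto $\hat\Sigma$. Its composition with $f$ is thus a submersion, and hence a fibration of the closed orientable manifold $M$.

It remains to put an orbifold metric on $\hat N$, with cone angle $\pi$ along $\hat\Sigma$ and curvature close to $-1$. We work equivariantly in $\matH^5$.

\subsection{Halving the cone angle} \label{cone:subsection}
This step is a variation on \cite{GT}. Let $g_{\matH}$ be the hyperbolic metric, $d$ the distance from an axis $\alpha\in\calA$, and $\theta$ the angle around it. For a function $\lambda$ with values in $[\frac12,1]$ set
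$$g_\lambda=g_{\matH}+(\lambda^2-1)\sinh^2(d)\,d\theta^2.$$
This metric is hyperbolic off $\alpha$ when $\lambda$ is constant. On $\{d\geq1\}$ the tensor $\sinh^2(d)\,d\theta^2$ and its first two covariant derivatives are bounded. Comparing 2-jets with the constant case, we see that there the curvature of $g_\lambda$ is $-1+O(|\nabla\lambda|+|\nabla^2\lambda|)$, provided these derivatives are small.

Fix a small $\epsilon>0$. Choose $T$ and a smooth $\chi\colon\matR\to[\frac12,1]$ that equals $\frac12$ on $(-\infty,1]$ and $1$ on $[T,\infty)$, with $|\chi'|,|\chi''|\leq\epsilon$. We now set $r=2T+3$. This fixes $R,p,c_0,C_0,C$, and only $q$ is still free.

In each cusp write $t=\log z$, and discard the region $t>t_q=\frac12\log q$. Let $c_1>0$ be a small constant independent of $q$, specified below. For large $q$ there is a function $\psi(t)\geq0$ on $t\leq t_q$, with $|\psi'|,|\psi''|\leq3$, such that:
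\begin{itemize}
\item $\psi=0$ for $t\leq t_0=\log Z_0+T+2$;
\item $\psi(t)+t+T\leq\log(c_1q)$, with equality near $t_q$.
\end{itemize}
Let $\psi_\alpha$ equal $\psi(t)$ in the horoballs where $\alpha$ ends, and zero elsewhere. Around $\alpha$ we use the metric $g_\lambda$ with
$$\lambda=\chi(\log\sinh d-\psi_\alpha).$$
Then $\lambda=\frac12$ on $\{d\leq1\}$, so the cone angle is $\pi$. On $\{d\geq1\}$ the argument of $\chi$ has universally bounded gradient and Hessian. So the curvature is $-1+O(\epsilon)$.

We check that the regions $\{\lambda\neq1\}$ of distinct axes are disjoint. A point outside the horoballs $\{t>t_0\}$ is within $T+2$ of $\matH_0$, and if $\lambda\neq1$ there then $d<T+1$. So Proposition \ref{sparse:prop}-(2) applies.

In a horoball $\{t>t_0\}$, only the axes ending at its center contribute. For these $\sinh d=\rho/z$, where $\rho$ is the Euclidean distance from the axis. So $\lambda\neq1$ implies $\rho<c_1q$. These tubes are disjoint for small $c_1$, by Proposition \ref{sparse:prop}-(3,4).

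Note that near $t=t_q$ the function $\lambda=\chi(T+\log(\rho/c_1q))$ depends only on $\rho/q$.

\subsection{The hyperbolic cores}
Let $\calO$ be the orbifold $\matR^3$ with cone angle $\pi$ along $\calR$. The reflections in the planes $y_j\in\matZ$ act on $\calO$. The quotient is a Coxeter orbifold on a cube, with angle $\pi/4$ at three pairwise skew edges and $\pi/2$ at the others. This is the hyperbolic Lambert cube obtained by cutting the right-angled dodecahedron along three orthogonal symmetry planes; the identification can be taken smooth, see \cite{Dav}. So $\calO$ has a hyperbolic metric $k_{\rm hyp}$ invariant under the translations $2\matZ^3$.

Fix a cusp and rescale the coordinates $y$ by $1/(qR)$. We claim that some diffeomorphism of $\matR^3$ carries $\calR$ to the rods of $\calA$, commutes with the translations induced by $\Gamma$, and is a translation on a tube around each rod. Moreover, the radius of the tubes and the bounds on all derivatives of the map and of its inverse are independent of $q$ and of the cusp.

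To see this, first ignore the displacements in Proposition \ref{sparse:prop}-(3). The two families orthogonal to the direction $y_j$ then lie at levels $a_j+2\matZ$ and $a_j'+2\matZ$. These levels are uniformly separated by (4). Take a diffeomorphism of $\matR$ that commutes with $2\matZ$, is a translation near each integer, and sends the even and odd integers to the corresponding levels. We can choose it from a compact family. The product of these three maps carries $\calR$ to the undisplaced rods. Then move each rod by its displacement, which is now $O(1/q)$, using a fixed bump function. The translations induced by $\Gamma$ lie in $2\matZ^3$ and preserve the displacements, so the claim is proved.

Choose $c_1$ so that the regions $\{\rho<c_1q\}$ lie in these tubes. Let $\vartheta$ be the linear coordinate along $m$, normalized so that the filled circles have period $2\pi$. Set $\tau=\log(qR)-t$, and let $\tau_q$ be its value at $t_q$. Near $\tau_q$, the metric constructed above takes the form
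$$d\tau^2+e^{2\tau}k,$$
where $k$ is an invariant orbifold metric on $\calO\times\matR$. Since $n/q$ is constant, $k$ does not depend on $q$ near the singular set. Everywhere it is uniformly positive and has uniformly bounded derivatives. On the other hand $\tau_q\to\infty$ as $q\to\infty$.

We continue the metric towards smaller $\tau$ with a slow deformation, as in Farrell -- Jones \cite{FJ}. On $[\tau_q/2,\tau_q]$ we use $d\tau^2+e^{2\tau}k_\tau$. Here $k_\tau$ is a convex combination that equals $k$ near $\tau_q$ and $\frac14(k_{\rm hyp}+d\vartheta^2)$ near $\tau_q/2$, with first and second $\tau$-derivatives of size $O(1/\tau_q)$.

Around a point at level $\tau_1$, dilate a local orbifold chart by $e^{\tau_1}$. The 2-jet of the metric then differs by $O(1/\tau_q)$ from that of $d\tau^2+e^{2(\tau-\tau_1)}k_*$ with $k_*$ constant. The latter metric is hyperbolic. So the curvature tends uniformly to $-1$ as $q\to\infty$.

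Finally, on $[\tau_q/2-1,\tau_q/2]$ we interpolate to
$$d\tau^2+\cosh^2(\tau)\,k_{\rm hyp}+\sinh^2(\tau)\,d\vartheta^2.$$
This changes the curvature by $O(e^{-\tau_q})$. The last metric is hyperbolic, and at $\tau=0$ it closes up smoothly by collapsing the circles in the direction $m$. All these metrics are invariant under the stabilizer of the cusp in $\Gamma$.

\subsection{Proof of Theorem \ref{main:teo}}
We have built an orbifold metric on $\hat N$ with cone angle $\pi$ along $\hat\Sigma$. It lifts to a Riemannian metric on $M$. Its curvature is as close to $-1$ as we wish, if we choose first $\epsilon$ small and then $q$ large. After a rescaling it lies in $[-1-\varepsilon,-1]$. The manifold $M$ fibers over the circle by Section \ref{M:subsection}. \qed

\subsection{Proof of Theorem \ref{fiber:teo}}
Let $F$ be a component of a fiber of $M$. It is closed and orientable. It is aspherical because $F\times\matR$ covers $M$. The group $\pi_1(M)=\pi_1(F)\rtimes\matZ$ is hyperbolic and torsion-free. If a non-trivial power of the monodromy were inner, $\pi_1(M)$ would contain $\pi_1(F)\times\matZ$, and hence $\matZ\times\matZ$. So $\Out(\pi_1(F))$ is infinite.

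A torsion-free hyperbolic group with infinite outer automorphism group splits non-trivially over a trivial or infinite cyclic subgroup \cite{Pau, BF}. In such a splitting of $\pi_1(F)$ the vertex groups would have infinite index. They would be fundamental groups of open aspherical 4-manifolds, and so have trivial fourth homology. The Mayer -- Vietoris sequence would then give $H_4(F)=0$, which is false. Hence $\pi_1(F)$ is not hyperbolic. \qed

\end{document}
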